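# Spectral synthesis fails for a discrete group: Cartan bimodules, groupoid quantales and their sheaves

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an explicit linear group Γ we construct an element of C\*ᵣ(Γ) and an element of the Fourier algebra A(Γ) that have disjoint supports and nonzero pairing. Hence spectral synthesis fails for a discrete group, A(Γ) has no approximate identity, and the Muhly–Saito–Solel spectral theorem for bimodules is false. Resende's localizability also fails, for free minimal actions of an exact group. In the positive direction, for every free action of a countable exact group on a compact space, the sheaves on the quantale of closed bimodules form the classifying topos of the action groupoid.

## 1. Introduction

Resende [R1] proved that the classifying topos $BG$ of an étale groupoid is equivalent to the category $\mathbf{Set}(\mathcal O(G))$ of sheaves on its quantale of open sets. One motivation given there is to understand sheaves on Mulvey's quantale $\operatorname{Max}\mathcal A$ of closed subspaces of a C\*-algebra. For locally compact Hausdorff $G$, the two quantales are linked by the homomorphism [R2]
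$$\iota:\mathcal O(G)\to\operatorname{Max}C^*_r(G),\qquad \iota(U)=\overline{C_c(U)}.$$
The basic question about this link is:

> If $a\in C_r^*(G)$ vanishes outside an open set $U$, does $a$ belong to $\iota(U)$?

Resende calls this property *localizability*. For the groupoid of a free action, it holds exactly when $\iota$ identifies $\mathcal O(G)$ with the quantale of all closed bimodules over the diagonal. Two older problems are weak\* forms of the same question.

**Synthesis for discrete groups.** Does every $x\in VN(\Gamma)$ lie in the weak\* closed span of the group elements occurring in its Fourier series? Equivalently, is $y\in\overline{y\cdot A(\Gamma)}$ for every $y\in A(\Gamma)$? The question goes back to Eymard [Ey]; see also [KL].

**The spectral theorem for bimodules.** Let $D$ be a Cartan subalgebra of a von Neumann algebra $M$. Muhly, Saito and Solel [MSS, Theorem 2.5] asserted that every weak\* closed $D$-bimodule in $M$ consists of all operators supported on some measurable subset of the associated equivalence relation. The proof has a gap, pointed out in [Ao], and the assertion became an open problem [CPZ, CS].

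### Previous results

- All three questions have positive answers for groups with the Haagerup–Kraus approximation property (AP) and for their crossed products [HK, Su, CN].
- The spectral theorem holds for hyperfinite algebras with separable predual [Fu]. It holds in general if the Bures topology replaces the weak\* topology [CPZ].
- Further sufficient conditions for localizability appear in [BEFPR, FK, AAK, BK]. Localizability fails for groupoids that are not inner exact; see [FK, §2]. That obstruction is absent for groups and for actions of exact groups.
- Some linear groups fail AP [LS]. This produces counterexamples in which operator-valued Fourier coefficients are required to lie in an arbitrary subspace [Su, CN]. It does not by itself produce counterexamples defined by supports.

To my knowledge, neither of the two older problems had been settled.

### New results

Let $R=\mathbb F_2[t,t^{-1}]$ and
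$$\Gamma=\left\{\begin{pmatrix}1&*&*\\0&m&*\\0&0&1\end{pmatrix}: m\in SL_3(R)\right\}\subset SL_5(R).$$

**Theorem A.** *There are $x\in C_r^*(\Gamma)$ and $y\in A(\Gamma)$ such that*
$$x(g)y(g)=0\quad\text{for all }g\in\Gamma,\qquad \langle x,y\rangle\ne0.$$

**Corollary B.** *Let $\Lambda$ be a countable group containing $\Gamma$, for example $SL_d(R)$ with $d\ge5$.*

1. *Some element of $C_r^*(\Lambda)$ is not in the weak\* closed span of the group elements occurring in its Fourier series. Spectral synthesis fails for $A(\Lambda)$, and $A(\Lambda)$ has no approximate identity, bounded or not.*
2. *For every free ergodic probability measure preserving action of $\Lambda$, the spectral theorem for bimodules fails for $L^\infty(X)\subset L^\infty(X)\rtimes\Lambda$.*
3. *For every action of $\Lambda$ on a compact Hausdorff space $X$ with an invariant Radon probability measure, $C(X)\rtimes_r\Lambda$ is not localizable.*

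The open set in (3) is clopen. The arXiv version of [FK, Theorem 2.3] states, without a separate proof, that a lemma about clopen subgroupoids extends to arbitrary clopen sets. Corollary B shows that this extension does not hold.

We also determine what survives at the level of sheaves. Let a countable group $\Lambda$ act freely on a compact Hausdorff space $X$. Put $G=\Lambda\ltimes X$, $D=C(X)$ and $\mathcal A=D\rtimes_r\Lambda$. Let $Q_D\subset\operatorname{Max}\mathcal A$ be the quantale of closed $D$-bimodules.

**Theorem C.**

1. *If $\Lambda$ is exact, then $\iota$ induces an isomorphism $\mathbf{Set}(\mathcal O(G))\cong\mathbf{Set}(Q_D)$. Thus $BG$ is equivalent to the full subcategory $\mathbf{Set}(Q_D)$ of $\mathbf{Set}(\operatorname{Max}\mathcal A)$.*
2. *If $\Lambda\supset\Gamma$ and $X$ has an invariant Radon probability measure, then $Q_D$ is not a frame. In particular, it is not the quantale of any groupoid.*

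Both parts apply to the translation action of $\Gamma$ on its closure in $SL_5(\mathbb F_2[[t+1]])$. This action is free and minimal and preserves Haar measure, and linear groups are exact [GHW].

The proof of (1) also shows that the intermediate C\*-algebras of $D\subset\mathcal A$ correspond to the open subgroupoids containing $X$. This was proved under AP in [BEFPR].

### Method

We construct probability measures $\omega_k$ that escape to infinity. Each difference $\omega_k-\omega_{k+1}$ is an average of operators of small norm supported on cosets of finite subgroups. This step uses Heisenberg estimates of Lafforgue's type (see [LS]) and adapts the products of root-subgroup averages of Oppenheim [Op] and de Laat–de la Salle [dLS].

The new feature is that $\omega_k$ is invariant under a central subgroup whose dimension over $\mathbb F_2$ is quadratic in $k$, while it occupies only $2^{O(k)}$ cosets of that subgroup. We use these central coordinates to write the differences as pointwise products $x_k\cdot y_k$ with summable norms. A summable correction then turns cancellation on average into disjointness of supports.

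## 2. Conventions

We identify $x\in VN(\Gamma)$ with its coefficient function $x(g)=\langle x\delta_e,\delta_g\rangle$. The Fourier algebra $A(\Gamma)$ is the predual of $VN(\Gamma)$, and finitely supported functions are dense in it. If $x$ or $y$ is finitely supported, then $\langle x,y\rangle=\sum_gx(g)y(g)$.

We write $\|x\|$ for the operator norm and $\|y\|_A$ for the Fourier norm. Elements of the group algebra are multiplied by convolution, and a dot denotes pointwise multiplication. For a finite subgroup $B$, the uniform probability measure $p_B$ is a projection.

We use three standard facts.

- Both norms dominate the supremum norm and are translation invariant. They are unchanged when a function on a subgroup is extended by zero.
- Multiplication by the indicator of a subgroup is contractive for both norms.
- A one-dimensional character of a finite subgroup has Fourier norm $1$.

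All intervals consist of integers. We write $[c\pm r]=[c-r,c+r]$ and $R_I=\operatorname{span}_{\mathbb F_2}\{t^j:j\in I\}$.

## 3. A sequence of measures escaping to infinity

Index rows and columns by $0,\dots,4$, and let $e_{ij}(f)$ be the elementary matrices. The subgroup $Z=e_{04}(R)$ is central in $\Gamma$. It is contained in the subgroup
$$\Gamma_0=\{g\in\Gamma:g_{01}=g_{02}=g_{03}=0\}.$$

Let $n_0\ge300$; it will be chosen in §5. For $n\ge n_0$ put
$$d_n=n^2-224n,\qquad B_n=e_{04}(R_{[0,d_n)}).$$
Let $S_n$ be the set of $g\in\Gamma$ such that
$$g_{0j}\in R_{[n^2\pm224n]},\qquad g_{ij}\in R_{[0\pm224n]}\qquad(1\le i\le3,\ 1\le j\le4).$$
Put $k_0=21n_0$, $n(k)=\lfloor k/21\rfloor$ and $\kappa=400$. Let $\varepsilon_j(g)\in\mathbb F_2$ be the coefficient of $t^j$ in $g_{04}$. These objects have the following properties.

**(S1)** We have $|S_n|\le2^{16(448n+1)}$, so $|S_{n(k)}|\le2^{\kappa k}$. The groups $B_n$ increase with $n$, and $[B_{n+224}:B_n]=2^{448n}$.

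**(S2)** The functions $\varepsilon_j$ with $0\le j<d_n$ are linear coordinates on $B_n$. They vanish on $S_n$ and satisfy $\varepsilon_j(gb)=\varepsilon_j(g)+\varepsilon_j(b)$ for $g\in\Gamma$ and $b\in B_n$. In particular, multiplication $S_n\times B_n\to\Gamma$ is injective.

**(S3)** If a coset of $Z$ outside $\Gamma_0$ meets both $S_n$ and $S_{n'}$, then $|n-n'|\le224$. Indeed, one of $g_{01},g_{02},g_{03}$ has a fixed nonzero value on the coset, so $|n^2-n'^2|\le224(n+n')$.

**Proposition 3.1.** *There are finitely supported probability measures $\omega_k$ on $\Gamma$, for $k\ge k_0$, such that $\omega_k(\Gamma_0)\to0$ and the following hold with $n=n(k)$.*

(a) *Both $\omega_k$ and $\omega_{k+1}$ are $B_n$-invariant.*

(b) *There are pairwise disjoint cosets $C_{k,1},\dots,C_{k,N_k}\subset S_n$ of finite subgroups, and functions $z_{k,i}$ supported on $C_{k,i}$, such that*
$$\Delta_k:=\omega_k-\omega_{k+1}=\frac1{N_k}\sum_{i=1}^{N_k}z_{k,i}\,p_{B_n},\qquad\|z_{k,i}\|\le2^{-n/2}.$$

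The proof occupies the rest of this section.

### Roots and words

We use eleven index pairs, called roots.

| | short | long |
|---|---|---|
| positive | 02, 12, 23, 24 | 03, 13, 14, 04 |
| negative | 21, 32 | 31 |

Write $\gamma=\alpha+\beta$ if $\{\alpha,\beta\}=\{ij,jl\}$ and $\gamma=il$, with $i,j,l$ distinct. Then $[e_\alpha(f),e_\beta(f')]=e_\gamma(ff')$, and $e_\gamma(R)$ commutes with $e_\alpha(R)$ and $e_\beta(R)$.

The positive root groups generate an upper unitriangular group $U^+$. The negative ones generate a lower unitriangular group $U^-$. In each of these groups, its long root groups are central.

Consider a product $\prod e_\alpha(f_\alpha)$ over the roots of one sign, in any order. Its entry at a short root $ij$ is $f_{ij}$. Its entry at a long root $ij$ is $f_{ij}$ or $f_{ij}+f_{i2}f_{2j}$, according to the order. Its other off-diagonal entries vanish.

Call an ordering of all eleven roots *admissible* if the positive roots come first. Since $U^+\cap U^-=\{1\}$, we obtain:

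**(U)** In any admissible order, the map $(f_\alpha)\mapsto\prod_\alpha e_\alpha(f_\alpha)$ is injective.

A *word* consists of an admissible order and a finite interval $I_\alpha$ for each root. Its measure is the ordered product $\prod_\alpha p_\alpha$, where $p_\alpha$ is uniform on $e_\alpha(R_{I_\alpha})$.

A word is *closed* if $I_\alpha+I_\beta\subset I_\gamma$ whenever $\gamma=\alpha+\beta$ with $\alpha,\beta$ short and of the same sign. In a closed word, the factors of each sign multiply to the uniform measure on the subgroup generated by their supports. Hence **a closed word can be put in any admissible order without changing its measure**.

### Moves

Suppose $\gamma=\alpha+\beta$, and these three roots occupy consecutive positions in a word, in any order. An *$n$-move* replaces $I_\gamma$ by an interval $I'_\gamma$ subject to:

**(M)** $|I_\gamma\cap I'_\gamma|\ge n$, and every element of $I_\gamma\triangle I'_\gamma$ has at least $n$ representations $a+b$ with $a\in I_\alpha$ and $b\in I_\beta$.

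**Lemma 3.2.** *If (M) holds, then $\|p_\alpha(p_\gamma-p'_\gamma)p_\beta\|\le2^{-n/2}$.*

*Proof.* Choose a finite interval $J$ containing $I_\gamma$, $I'_\gamma$ and $I_\alpha+I_\beta$. All four projections commute with $e_\gamma(R_J)$. We may therefore work on the eigenspace of a character $\chi$ of $R_J$.

On this space, $p_\gamma-p'_\gamma$ is a scalar in $\{0,1,-1\}$. Suppose it is nonzero. Then $\chi(t^j)=1$ for $j\in I_\gamma\cap I'_\gamma$, and $\chi(t^c)=-1$ for some $c\in I_\gamma\triangle I'_\gamma$. Choose such a $c$ closest to the intersection. Then $\chi(t^j)=1$ for the $n$ integers immediately on one side of $c$.

The representations of $c$ include $(a+i)+(b-i)$ for $0\le i<n$, for suitable $a,b$. The matrix $(\chi(t^{c+i-j}))_{0\le i,j<n}$, written additively over $\mathbb F_2$, is unitriangular. So the pairing $(f,f')\mapsto\chi(ff')$ on $R_{I_\alpha}\times R_{I_\beta}$ has rank at least $n$.

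The commutator relation gives
$$p_\alpha e_\beta(f')p_\alpha=\chi(ff')\,p_\alpha e_\beta(f')p_\alpha\qquad(f\in R_{I_\alpha},\ f'\in R_{I_\beta}).$$
Thus $p_\alpha e_\beta(f')p_\alpha$ vanishes for all but a fraction at most $2^{-n}$ of the elements $f'$. It follows that $\|p_\alpha p_\beta\|^2=\|p_\alpha p_\beta p_\alpha\|\le2^{-n}$ on the eigenspace. ∎

To verify (M) we use an elementary count. If $I\supset[c\pm r]$ and $I'\supset[c'\pm r']$ with $r,r'\ge n$, then every element of
$$[(c+c')\pm(r+r'-n)]\tag{1}$$
has at least $n$ representations in $I+I'$.

### Twenty-one moves from level $n$ to level $n+1$

Put $c_\alpha(n)=n^2$ for $\alpha\in\{02,03,04\}$ and $c_\alpha(n)=0$ otherwise. Abbreviate $c_\alpha=c_\alpha(n)$, and note that $c_{\alpha+\beta}=c_\alpha+c_\beta$. The *level $n$ word* has intervals
$$I^n_\alpha=\begin{cases}[c_\alpha\pm10n]&\alpha\text{ short},\\ [c_\alpha\pm25n]&\alpha\text{ long},\ \alpha\ne04,\\ [0,n^2+25n]&\alpha=04.\end{cases}$$
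It is closed. Direct calculation gives
$$\begin{array}{lll}
\alpha\text{ short:}&[c_\alpha\pm8n]\subset I^n_\alpha\cap I^{n+1}_\alpha,&I^n_\alpha\triangle I^{n+1}_\alpha\subset[c_\alpha\pm13n];\\[2pt]
\alpha\text{ long:}&[c_\alpha\pm23n]\subset I^n_\alpha\cap I^{n+1}_\alpha,&I^n_\alpha\triangle I^{n+1}_\alpha\subset[c_\alpha\pm28n].
\end{array}\tag{2}$$

Every short root has a decomposition $\beta=\gamma'+\delta$, with $\gamma'$ long of the same sign and $\delta$ short of the opposite sign:
$$\begin{gathered}02=03+32,\qquad12=13+32,\qquad23=13+21,\\24=14+21,\qquad21=31+23,\qquad32=31+12.\end{gathered}\tag{3}$$
Suppose each of $I_{\gamma'}$ and $I_\delta$ is at level $n$ or $n+1$. By (1) and (2), every element of $[c_\beta\pm30n]$ then has at least $n$ representations in $I_{\gamma'}+I_\delta$.

**First update the five long roots, one at a time.** Write the long root $\gamma=ij$ as $\alpha+\beta$, with $\alpha=i2$ and $\beta=2j$. Write $\beta=\gamma'+\delta$ as in (3). Reorder the current closed word so that it contains the consecutive string
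$$\gamma,\ \alpha,\ \beta,\ \gamma',\ \delta.$$
Omit the initial $\gamma$ if $\gamma=\gamma'$, and reverse the string if $\gamma$ is negative. This is compatible with admissibility, since the only change of sign is between $\gamma'$ and $\delta$. Each of the triples $\{\alpha,\beta,\gamma\}$ and $\{\beta,\gamma',\delta\}$ is consecutive. Make three moves:

1. Enlarge $I_\beta$ to $[c_\beta\pm20n]$, using $\beta=\gamma'+\delta$.
2. Replace $I^n_\gamma$ by $I^{n+1}_\gamma$, using $\gamma=\alpha+\beta$. Here (1) has radius $29n$, so (M) follows from (2).
3. Restore $I_\beta=I^n_\beta$, using $\beta=\gamma'+\delta$.

The resulting word is closed. Indeed, sums of short intervals have radius $20n$, and each long interval contains the interval of radius $23n$ about its level $n$ centre.

**Then update the six short roots, one at a time.** Reorder so that the triple in (3) is consecutive, and replace $I^n_\beta$ by $I^{n+1}_\beta$. This is an $n$-move by (2). Both intervals lie in $[c_\beta(n+1)\pm12(n+1)]$, and all long intervals are now at level $n+1$. So the word remains closed.

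These $15+6=21$ moves lead to the level $n+1$ word. Number them $k=21n,\dots,21n+20$, and let $\omega_k$ be the measure just before move $k$.

### Proof of Proposition 3.1

Throughout the moves with $n(k)=n$, we have $I_\alpha\subset[c_\alpha\pm28n]$ for $\alpha\ne04$. We also have $[0,n^2+25n]\subset I_{04}\subset[0,n^2+28n]$. The latter gives (a).

Since $U^-\subset\Gamma_0$, a product in admissible order can lie in $\Gamma_0$ only if $f_{02}=0$. Hence $\omega_k(\Gamma_0)\le2^{-16n}$.

For (b), factor the central projection $p_{B_n}$ out of $p_{04}$ by deleting $[0,d_n)$ from $I_{04}$. This does not affect (M). Then
$$\Delta_k=\mu\,z\,\nu\,p_{B_n},\qquad z=p_\alpha(p_\gamma-p'_\gamma)p_\beta.$$
Here $\alpha,\beta,\gamma$ are the roots of the move, with $\alpha$ preceding $\beta$. The measures $\mu$ and $\nu$ are the products of the factors to the left and right of this triple. Lemma 3.2 gives $\|z\|\le2^{-n/2}$.

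Put $J_\tau=[c_\tau\pm56n]$ for $\tau\ne04$, and $J_{04}=[n^2\pm224n]$. Since $I_\alpha+I_\beta\subset J_\gamma$, the set
$$L=e_\alpha(R_{I_\alpha})\,e_\gamma(R_{J_\gamma})\,e_\beta(R_{I_\beta})$$
is a finite subgroup. It contains the support of $z$.

By (U), $\mu$ and $\nu$ are uniform on their supports. Also by (U), the cosets $gLg'$ with $g\in\operatorname{supp}\mu$ and $g'\in\operatorname{supp}\nu$ are pairwise disjoint. Take these as the $C_{k,i}$, with $z_{k,i}=\delta_gz\delta_{g'}$.

It remains to check that they lie in $S_n$. Each of their elements is a product $uv$ with $u\in U^+$, $v\in U^-$ and parameters $f_\tau\in R_{J_\tau}$. By the description of the entries above, $u_{04}\in R_{[n^2\pm224n]}$ and $u_{0j}\in R_{[n^2\pm112n]}$ for $1\le j\le3$. All other entries of $u$, and all entries of $v$, lie in $R_{[0\pm112n]}$. Since $v$ belongs to the middle $SL_3$ block, $uv\in S_n$. ∎

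## 4. Two tools

### Sign functions

A *sign function of order $m$* is a function on $\Gamma$ of the form
$$\xi=(-1)^{\varepsilon_{j_1}\varepsilon_{j_2}+\dots+\varepsilon_{j_{2m-1}}\varepsilon_{j_{2m}}+\lambda}.$$
Here $j_1,\dots,j_{2m}\ge0$ are distinct, and $\lambda$ is a linear form in finitely many other coordinates $\varepsilon_j$ with $j\ge0$. The pointwise product of sign functions on disjoint sets of coordinates is a sign function, and the orders add.

We have $(-1)^{ab}=\tfrac12\big(1+(-1)^a+(-1)^b-(-1)^{a+b}\big)$. Hence the Fourier expansion of $\xi$ in its coordinates has exactly $4^m$ terms, each with coefficient $\pm2^{-m}$. If $\lambda\ne0$, there is no constant term. For a fixed quadratic part, different forms $\lambda$ give disjoint Fourier supports.

Suppose all coordinates of $\xi$ have index less than $d_n$, and let $F$ be a coset of $B_n$. By (S2), translating $F$ to $B_n$ changes only the signs of the Fourier coefficients. Therefore
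$$\|\xi\cdot1_F\|=2^{-m}|F|,\qquad\|\xi\cdot1_F\|_A=2^m.\tag{4}$$

### From orthogonality to disjoint supports

**Lemma 4.1.** *Let $a_1,\dots,a_r$ be positive integers. Put $s=2+\sum a_i$ and*
$$\mathsf Y(\xi,\eta)=\sum_{i=1}^ra_i\xi_i+\sum_{j=1}^s\eta_j.$$
*For every $v\in\mathbb C^r$ with $\sum a_iv_i=0$ there is a multilinear polynomial*
$$\mathsf X(\xi,\eta)=\sum_{i=1}^rv_i\xi_i+(\text{terms of degree at least }3)$$
*such that $\mathsf X\mathsf Y=0$ on $\{\pm1\}^{r+s}$. The absolute values of its coefficients sum to at most $K\max|v_i|$, where $K$ depends only on $a_1,\dots,a_r$.*

*Proof.* Let $\Omega$ be the zero set of $\mathsf Y$ in the cube. For each $\xi\in\{\pm1\}^r$, the integer $\sum a_i\xi_i$ has the parity of $s$ and absolute value at most $s-2$. So there is a nonconstant $\eta$ with $(\xi,\eta)\in\Omega$.

Thus the span of $\Omega$ projects onto $\mathbb C^r$. Permuting the entries of $\eta$ shows that the span contains every $(0,u)$ with $\sum u_j=0$. Its dimension is therefore at least $r+s-1$, so it is the whole hyperplane $\mathsf Y=0$.

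Write $(v,0)=\sum_{\zeta\in\Omega}c_\zeta\zeta$, with coefficients depending linearly on $v$. For $\sigma=(\xi,\eta)$ put
$$\mathsf X(\sigma)=\frac12\sum_{\zeta\in\Omega}c_\zeta\Big(\prod_i(1+\zeta_i\sigma_i)-\prod_i(1-\zeta_i\sigma_i)\Big).$$
On the cube, this polynomial vanishes outside $\Omega=-\Omega$. It has only terms of odd degree, and its linear part is $\sum v_i\xi_i$. The bound follows from linearity in $v$. ∎

## 5. Proof of Theorem A

Implied constants in this section are absolute. In particular, they do not depend on $n_0$.

### Step 1. Parameters and coordinates

Put
$$h=21\cdot225,\qquad s_*=2+h\,2^{10\kappa h},\qquad w_k=2^{-10\kappa k},\qquad\rho_k=2^{-n(k)/4}.$$
Then $\sum\rho_k<\infty$. Choose integers $m_k$ such that
$$\rho_k/2<w_kN_k2^{m_k}\le\rho_k.\tag{5}$$
Since $1\le N_k\le|S_{n(k)}|\le2^{\kappa k}$, we have $5\kappa k\le m_k\le10\kappa k$.

Divide the coordinates $\varepsilon_j$, $j\ge0$, into classes according to $j\bmod(h+s_*)$. Call $h$ of the classes *main* and the other $s_*$ *auxiliary*. Choose sign functions as follows.

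- For move $k$, use main class number $k\bmod h$. Choose $\xi_{k,1},\dots,\xi_{k,N_k}$ of order $m_k$. They have a common quadratic part in the first $2m_k$ coordinates of the class, and distinct nonzero linear parts in the next $\kappa k+1$ coordinates.
- For $\ell\ge k_0$ and $1\le j\le s_*$, choose $\eta_{\ell,j}$ of order $5\kappa\ell$ in the first $10\kappa\ell$ coordinates of the $j$th auxiliary class.

The coordinates used by the $\eta_{\ell,j}$ and by the $\xi_{k,i}$ with $k<\ell+h$ have indices $O(\ell)$. On the other hand, $d_{n(\ell)}$ grows quadratically in $\ell$. **Fix $n_0$ so large that all these indices are less than $d_{n(\ell)}$, for every $\ell\ge k_0$.**

### Step 2. Factoring the differences

With $n=n(k)$, define
$$\tilde x_k=\frac1{w_kN_k}\sum_i\xi_{k,i}\cdot(z_{k,i}p_{B_n}),\qquad\tilde y_k=w_k\sum_i\xi_{k,i}\cdot1_{C_{k,i}B_n}.$$
By (S2), $\xi_{k,i}(gb)=\xi_{k,i}(b)$ for $g\in S_n$ and $b\in B_n$. Expand $\xi_{k,i}|_{B_n}=\sum_\theta\hat\xi_{k,i}(\theta)\theta$ in characters, and put $P_\theta=\theta/|B_n|$. The $P_\theta$ are mutually orthogonal *central* projections, and
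$$\tilde x_k=\frac1{w_kN_k}\sum_\theta\Big(\sum_i\hat\xi_{k,i}(\theta)z_{k,i}\Big)P_\theta.$$
For each $\theta$, at most one index $i$ contributes. By Proposition 3.1(b) and (5),
$$\|\tilde x_k\|\le\frac{2^{-m_k}2^{-n/2}}{w_kN_k}\le2\rho_k.$$

Write $C_{k,i}=gL$ with $L$ a finite subgroup. By (S2), $LB_n\cong L\times B_n$. So $\xi_{k,i}\cdot1_{C_{k,i}B_n}$ is a translate of $\sum_\theta\hat\xi_{k,i}(\theta)(1\otimes\theta)$, and its Fourier norm is at most $2^{m_k}$. Hence
$$\|\tilde y_k\|_A\le w_kN_k2^{m_k}\le\rho_k.$$

Let $x_k$ and $y_k$ be obtained by multiplying $\tilde x_k$ and $\tilde y_k$ by $1-1_{\Gamma_0}$. This at most doubles the norms. The series
$$x^0=\sum_{k\ge k_0}x_k\in C_r^*(\Gamma),\qquad y^0=\sum_{k\ge k_0}y_k\in A(\Gamma)$$
therefore converge absolutely.

### Step 3. Cells

Put $W_k=\big(\bigcup_iC_{k,i}B_{n(k)}\big)\setminus\Gamma_0$. This set contains the supports of $x_k$ and $y_k$.

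Consider a coset of $Z$ that meets some $W_k$, and let $\ell$ be the least such $k$. Divide this coset into cosets of $B_{n(\ell)}$. Those that meet $\bigcup_kW_k$ are called *cells of rank $\ell$*. The cells are finite and pairwise disjoint, and they cover $\bigcup_kW_k$.

For a cell $F$ of rank $\ell$, let $T(F)=\{k:F\cap W_k\ne\varnothing\}$. By (S3), every $k\in T(F)$ satisfies $n(k)\le n(\ell)+224$. Thus $T(F)\subset[\ell,\ell+h)$. By (S1), the number of cells of rank $\ell$ is at most
$$h\,2^{\kappa(\ell+h)}\,2^{448n(\ell)}=O(2^{2\kappa\ell}).\tag{6}$$

Let $k\in T(F)$. Since $B_{n(\ell)}\subset B_{n(k)}$, the cell lies in exactly one set $C_{k,i}B_{n(k)}$. Write $\xi_k=\xi_{k,i}$ for the corresponding sign function. By Proposition 3.1(a), $\Delta_k$ has a constant value $\Delta_{k,F}$ on $F$, and $|\Delta_{k,F}|\le1/|F|$. On $F$ we have
$$x^0=\sum_{k\in T(F)}\frac{\Delta_{k,F}}{w_k}\,\xi_k,\qquad y^0=\sum_{k\in T(F)}w_k\,\xi_k.\tag{7}$$

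Since $\omega_k(g)\le1/|B_{n(k)}|\to0$, we have $\sum_k\Delta_k=\omega_{k_0}$ pointwise. So the cells cover $\operatorname{supp}\omega_{k_0}\setminus\Gamma_0$, and
$$\sum_{k\in T(F)}\Delta_{k,F}=\omega_{k_0}(g)\qquad(g\in F).\tag{8}$$

The functions $\xi_k$, $k\in T(F)$, have mean zero on $F$ and use disjoint coordinates. They are therefore orthogonal on $F$. Hence $\sum_{g\in F}x_k(g)y_l(g)$ is zero for $k\ne l$, and equals $\sum_{g\in F}\Delta_k(g)$ for $k=l$.

We now sum in two different orders. Put $q=\omega_{k_0}(\Gamma\setminus\Gamma_0)$. Absolute convergence in norm, together with $\omega_k(\Gamma_0)\to0$, gives
$$\langle x^0,y^0\rangle=\sum_k\sum_{g\notin\Gamma_0}\Delta_k(g)=q-1.\tag{9}$$
Summing within each cell first and using (8) gives
$$\sum_F\sum_{g\in F}x^0(g)y^0(g)=\sum_F\omega_{k_0}(F)=q.\tag{10}$$

### Step 4. Making the supports disjoint

For each cell $F$ we construct corrections $x_F,y_F$ supported on $F$ such that
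$$(x^0+x_F)\cdot(y^0+y_F)=0\quad\text{on }F.\tag{11}$$
Only finitely many cells meet $\operatorname{supp}\omega_{k_0}$. For these, take $x_F=-x^0\cdot1_F$ and $y_F=0$.

Let $F$ be any other cell, of rank $\ell$. For $k\in T(F)$ put
$$a_k=w_k/w_{\ell+h},\qquad v_k=\Delta_{k,F}/w_k.$$
The $a_k$ are positive integers at most $2^{10\kappa h}$, and there are at most $h$ of them. By (8), $\sum a_kv_k=0$. Lemma 4.1 therefore applies, with $s\le s_*$. Only finitely many tuples $(a_k)$ can occur, so its constant $K$ is uniformly bounded.

Substitute the functions $\xi_k$ and $\eta_{\ell,1},\dots,\eta_{\ell,s}$ for the variables. Define $x_F$ and $y_F$ by requiring that, on $F$,
$$x^0+x_F=\mathsf X(\xi,\eta),\qquad y^0+y_F=w_{\ell+h}\mathsf Y(\xi,\eta).$$
Then (11) holds.

By (7), $y_F=w_{\ell+h}\sum_{j\le s}\eta_{\ell,j}\cdot1_F$. By (4),
$$\|y_F\|_A\le s_*\,2^{-10\kappa\ell}\,2^{5\kappa\ell}=O(2^{-5\kappa\ell}).$$

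Also by (7), $x_F$ consists of the terms of $\mathsf X$ of degree at least $3$. The substituted functions use disjoint coordinates, and each has order at least $5\kappa\ell$. Each such monomial is therefore a sign function of order at least $15\kappa\ell$. Since $|v_k|=O(2^{10\kappa\ell}/|F|)$, equation (4) gives
$$\|x_F\|=O(2^{10\kappa\ell}\,2^{-15\kappa\ell})=O(2^{-5\kappa\ell}).$$

By (6), both families of corrections are absolutely summable. Define
$$x=x^0+\sum_Fx_F\in C_r^*(\Gamma),\qquad y=y^0+\sum_Fy_F\in A(\Gamma).$$
Both functions vanish outside the cells, so $x\cdot y=0$ everywhere by (11). Finally, by (10),
$$\begin{aligned}\langle x,y\rangle-\langle x^0,y^0\rangle&=\sum_F\big(\langle x_F,y\rangle+\langle x^0,y_F\rangle\big)\\&=\sum_F\sum_{g\in F}\big(x(g)y(g)-x^0(g)y^0(g)\big)=-q.\end{aligned}$$
Together with (9), this gives $\langle x,y\rangle=-1$. ∎

## 6. Proof of Corollary B

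Extend $x$ and $y$ by zero to $\Lambda$, and put $E=\{g:x(g)\ne0\}$. Write $u_g$ for the canonical unitaries.

**(1)** The normal functional $y$ annihilates every $u_g$ with $g\in E$, but it does not annihilate $x$. So $x$ is not in their weak\* closed span.

Dually, $x$ annihilates every finitely supported function vanishing on $E$. Thus $y$ vanishes on $E$ but is not a limit of such functions. This says that $E$ is not a set of synthesis.

For finitely supported $f$ we have $\langle x,y\cdot f\rangle=0$. By density, this holds for every $f\in A(\Lambda)$. Hence $y\notin\overline{y\cdot A(\Lambda)}$, which excludes any approximate identity.

**(2)** Let $M=L^\infty(X,\mu)\rtimes\Lambda$. Compose $y$ with the trace-preserving conditional expectation $M\to VN(\Lambda)$. This gives a normal functional $\varphi$ with
$$\varphi(fu_g)=y(g)\int f\,d\mu,\qquad\varphi(x)=-1.$$
Let $V$ be the weak\* closed span of the spaces $L^\infty(X)u_g$ for $g\in E$. It is an $L^\infty(X)$-bimodule annihilated by $\varphi$, so $x\notin V$.

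Suppose $V$ consisted of all operators supported on a subset $S$ of the orbit relation. Then $S$ would contain the graph of every $g\in E$, up to null sets. Since $x$ is supported on the union of these graphs, we would have $x\in V$, a contradiction.

**(3)** The construction of $\varphi$ requires only an invariant probability measure. Pull it back to $C(X)\rtimes_r\Lambda$. It annihilates $\iota(X\times E)$ but not $x$, although $x$ vanishes outside $X\times E$. ∎

## 7. Sheaves: proof of Theorem C

We recall the definition from [R1]. For an involutive quantale $Q$, the objects of $\mathbf{Set}(Q)$ are the $Q$-valued matrices $M$ with $M=M^*=M^2$. A morphism $F:M\to N$ is a matrix such that
$$NF=F=FM,\qquad FF^*\le N,\qquad M\le F^*F.$$
If $M$ and $N$ have entries in $Q_D$, then so does every $\operatorname{Max}\mathcal A$-valued morphism $F=NFM$. Thus $\mathbf{Set}(Q_D)$ is a full subcategory of $\mathbf{Set}(\operatorname{Max}\mathcal A)$.

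Identify $G$ with $X\times\Lambda$, where $(p,g)$ is the arrow from $g^{-1}p$ to $p$. An element $a\sim\sum a_gu_g$ of $\mathcal A$ is the function $(p,g)\mapsto a_g(p)$. For an open set $U=\bigcup_g U_g\times\{g\}$, the space $\iota(U)$ is the closed span of the spaces $C_0(U_g)u_g$. This description shows that $\iota:\mathcal O(G)\to Q_D$ is a homomorphism of involutive quantales.

For $V\in Q_D$ put $\sigma(V)=\bigcup_{a\in V}\{a\ne0\}$. Clearly $\sigma\iota=\mathrm{id}$.

**Lemma 7.1.** *We have $\iota\sigma(V)\subset V$, and $\sigma$ is a homomorphism of involutive quantales.*

*Proof.* Let $K\subset\Lambda\setminus\{e\}$ be finite. By freeness, there are finitely many $f_i\ge0$ in $D$ with $\sum f_i^2=1$ and $f_i\,g(f_i)=0$ for $g\in K$. The contraction $a\mapsto\sum f_iaf_i$ fixes $D$ and annihilates $Du_g$ for $g\in K$.

Approximating $a$ by finite sums shows that $a_e$ lies in the closed bimodule generated by $a$. Applying this to $au_g^*$ gives $a_gu_g\in V$ for every $a\in V$. So the closed ideal $\{f\in D:fu_g\in V\}$ equals $C_0(\sigma(V)_g)$. This proves the first claim.

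The map $\sigma$ preserves joins and the involution. The convolution formula gives $\sigma(VW)\subset\sigma(V)\sigma(W)$. The reverse inclusion follows from $VW\supset\iota\sigma(V)\,\iota\sigma(W)=\iota(\sigma(V)\sigma(W))$. ∎

**Lemma 7.2.** *Suppose $\Lambda$ is exact and $H\subset G$ is an open subgroupoid. If $a\in\mathcal A$ vanishes outside $H$, then $a\in\iota(H)$.*

*Proof.* Regard $D^{**}$ as a subalgebra of $\mathcal A^{**}$. We first construct a $*$-homomorphism
$$\Theta:D^{**}\rtimes_r\Lambda\to\mathcal A^{**},\qquad\Theta(fu_g)=fu_g,$$
by the standard bidual argument (compare [BO, Chapter 9]).

By Kaplansky's theorem, there is a directed set $I$ such that every element of $D^{**}$ is the strong\* limit of a bounded net in $D$ indexed by $I$. Let $\mathcal N\subset\ell^\infty(I,\mathcal A)$ be the C\*-algebra of bounded nets that converge strong\* in $\mathcal A^{**}$. Put $\mathcal D=\mathcal N\cap\ell^\infty(I,D)$.

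The C\*-subalgebra of $\mathcal N$ generated by $\mathcal D$ and the constant nets $u_g$ is $\mathcal D\rtimes_r\Lambda$, because the coordinatewise conditional expectation is faithful. Let $J$ be the kernel of $\lim:\mathcal D\to D^{**}$. The limit homomorphism annihilates $J\rtimes_r\Lambda$. By exactness,
$$(\mathcal D\rtimes_r\Lambda)/(J\rtimes_r\Lambda)=D^{**}\rtimes_r\Lambda.$$
So the limit homomorphism induces $\Theta$, which is the identity on $\mathcal A$.

Let $q_g\in D^{**}$ be the indicator of $H_g$. Since $H$ is a subgroupoid,
$$q_{g^{-1}}=g^{-1}(q_g),\qquad q_g\,g(q_{g'})\le q_{gg'}.$$
On finite sums define $P(\sum f_gu_g)=\sum q_gf_gu_g$. Consider the regular representation on $\ell^2(\Lambda)$ at a point $p$ of the spectrum of $D^{**}$. There $P$ retains the matrix entry $(s,s')$ exactly when $q_{ss'^{-1}}(sp)=1$. The displayed identities make this relation symmetric and transitive. Thus $P$ is a block diagonal compression in every such representation. It therefore extends to a contraction of $D^{**}\rtimes_r\Lambda$.

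Since $q_ga_g=a_g$ for all $g$, we have $P(a)=a$. Choose finite sums $a^{(i)}\in\mathcal A$ converging to $a$ in norm. Then $\Theta P(a^{(i)})\to a$ in norm. Each $\Theta P(a^{(i)})$ lies in the weak\* closure of $\iota(H)$ in $\mathcal A^{**}$, and hence so does $a$. By Hahn–Banach, $a\in\iota(H)$. ∎

**Proof of Theorem C(1).** Suppose $V\in Q_D$ satisfies $VV^*V\subset V$. Then $V=VV^*V$ by [R2, Theorem 2.1].

Put $U=\sigma(V)$ and $V_0=\iota(U)$. By Lemma 7.1, $V_0\subset V$ and $UU^{-1}U\subset U$. So $UU^{-1}$ and $U^{-1}U$ are open subgroupoids. Lemma 7.2 gives $VV^*\subset V_0V_0^*$ and $V^*V\subset V_0^*V_0$. Therefore
$$V=VV^*V\subset V_0V_0^*V\subset V_0V^*V\subset V_0V_0^*V_0\subset V_0.$$
Thus $V=\iota\sigma(V)$. In particular, this applies to every intermediate C\*-algebra.

Every object or morphism $F$ of $\mathbf{Set}(Q_D)$ satisfies $FF^*F\le F$. Hence each of its entries satisfies $VV^*V\subset V$. It follows that $\iota$ and $\sigma$, applied entrywise, are mutually inverse functors. Finally, $\mathbf{Set}(\mathcal O(G))\simeq BG$ by the main theorem of [R1]. ∎

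**Proof of Theorem C(2).** Let $V$ be the closed bimodule generated by $x$. Its elements vanish outside $X\times E$, so
$$\bigvee_g(V\wedge Du_g)\subset\iota(X\times E).$$
The right side does not contain $x$, by the proof of Corollary B(3). But $V\wedge\bigvee_gDu_g=V$ does contain $x$. So the frame distributive law fails. ∎

The construction in this paper uses finite root subgroups and an infinite centre. It does not decide spectral synthesis for $SL_3(\mathbb Z)$.
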